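\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist{nosep,topsep=1ex}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tOh}{\tilde{\Oh}}
\newcommand{\ted}{\mathsf{ted}}
\newcommand{\Sub}{\mathsf{sub}}
\newcommand{\score}{\mathsf{score}}
\newcommand{\loss}{\mathsf{loss}}
\newcommand{\hgt}{\mathsf{ht}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\sm}{\setminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}

\title{$\tOh(n+k^{3.686})$-time Algorithm for Bounded Tree Edit Distance}
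\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{tree edit distance} of two ordered labeled forests is the least number of node insertions, deletions, and relabelings that turn one into the other. For forests of total size $n$ at distance at most $k$, Das, Gilbert, Hajiaghayi, Kociumaka, Saha, and Saleh (FOCS'22) computed it in $\tOh(n+k^{15})$ time. The best bound so far is $\Oh(n+k^6\log k)$, by Kociumaka and Shahali (ESA'25).

We give a deterministic algorithm running in $\tOh(n+k^{(5+\omega)/2+\epsilon})\le\tOh(n+k^{3.686})$ time, where $\omega$ is the matrix multiplication exponent. Without fast matrix multiplication, it takes $\tOh(n+k^4)$ time. In both cases, the second term is $k$ times the best known cost of comparing two forests of size~$k$.
\end{abstract}

\section{Introduction}

Tree edit distance extends string edit distance to hierarchical data, such as structured documents and RNA secondary structures. We study its unweighted version, in which every edit costs one. Tai's polynomial-time algorithm~\cite{Tai} was improved to $\Oh(n^4)$ time by Zhang and Shasha~\cite{ZS}, to $\Oh(n^3\log n)$ by Klein~\cite{Klein}, and to $\Oh(n^3)$ by Demaine, Mozes, Rossman, and Weimann~\cite{DMRW}. Mao~\cite{Mao} obtained a truly subcubic bound, and Nogler, Polak, Saha, Vassilevska Williams, Xu, and Ye~\cite{NPS} reached $n^{(3+\omega)/2+o(1)}$.

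Similar inputs can be compared much faster. For strings at distance at most $k$, time $\Oh(n+k^2)$ suffices~\cite{Myers,LV}. For forests, Akmal and Jin~\cite{AJ} gave an $\tOh(nk^2)$-time algorithm.\footnote{Throughout, $\tOh(\cdot)$ hides factors polylogarithmic in $n$.} Das, Gilbert, Hajiaghayi, Kociumaka, Saha, and Saleh~\cite{DGH22} made the dependence on $k$ additive, with a randomized $\tOh(n+k^{15})$-time algorithm. A kernel of size $\Oh(k^5)$ then led to $\Oh(n+k^7\log k)$ time~\cite{DGH23}, and Kociumaka and Shahali~\cite{KS} exploited repetitions in such a kernel to reach $\Oh(n+k^6\log k)$, even with weights. The recent work of Hu, Kociumaka, Nogler, and Saha~\cite{HKNS} on approximate and dynamic algorithms still lists this as the best exact bound for small $k$.

\subsection*{Our Result}

Let $\ted_{\le k}(F,G)$ equal the distance $\ted(F,G)$ when the latter is at most $k$, and $\infty$ otherwise.

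\begin{theorem}\label{thm:main}
For every constant $\epsilon>0$, there is a deterministic algorithm that, given forests $F,G$ of total size $n$ and an integer $k\ge1$, computes $\ted_{\le k}(F,G)$ in $\tOh(n+k^{(5+\omega)/2+\epsilon})$ time. A variant that does not use fast matrix multiplication takes $\tOh(n+k^4)$ time.
\end{theorem}

The bound $\omega<2.371339$~\cite{ADV} gives an exponent below $3.686$, and the recently announced bound $\omega\le9/4$~\cite{OAI} gives $3.625+\epsilon$. The running time is thus near-linear for $k\le n^{0.27}$, compared with $k\le n^{1/6}$ before, and it improves on $\tOh(nk^2)$ up to $k=n^{0.59}$.

The natural goal is the exponent $(3+\omega)/2$, since anything smaller would, for $k=n$, speed up the unbounded problem. Theorem~\ref{thm:main} falls short of this goal by a factor of $k$.

\section{Technical Overview}

Our algorithm does not build a kernel. Its core is a procedure that receives a \emph{hint}, that is, a mapping $\A$ of cost $\Oh(K)$ between the two forests, and returns an optimal mapping. Gorbachev and Kociumaka~\cite{GK} refine approximate alignments of weighted strings in this way. Our procedure computes upper bounds on distances between subtrees, and these bounds are exact for all pairs of a fixed, unknown optimal mapping $\B$.

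\paragraph{Forest Contraction:}
To obtain a hint, we shrink both forests by a constant factor, solve the smaller instance, and expand its solution. The contraction combines tree recompression~\cite{JL} with the treatment of runs used in edit-sensitive parsing~\cite{CM}. Section~\ref{sec:contract} shows that all rounds together increase the distance only by a polylogarithmic factor.

\paragraph{Locating Deviations:}
Subtrees of size $\Oh(K)$ are compared by an algorithm for the unbounded problem, so we must limit the number of calls. As observed for strings by Cassis, Kociumaka, and Wellnitz~\cite{CKW}, the input is repetitive wherever two cheap alignments stay apart. In a forest, however, a deviation at an opening parenthesis can force another one at the distant closing parenthesis, far from all edits of $\A$. Section~\ref{sec:dev} shows that deviations of size $s$ are nevertheless confined to $\tOh(K/s)$ repetitive segments, which can be found without knowing $\B$. As a result, $\tOh(K^3/s^2)$ calls on forests of size $\Oh(s)$ suffice.

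\paragraph{Furthest-Reaching Sweeps:}
Larger subtrees are processed one path at a time. Section~\ref{sec:sweep} adapts the Landau--Vishkin rule, which keeps only the furthest state on each diagonal, to states that grow on both sides of a path. The left side, the right side, and the path itself each have an offset, which suggests $K^3$ diagonals. We show that the path can always be counted with one of the two sides, leaving $\Oh(K^2)$ diagonals. The hint limits the number of costs needed on each of them, and the total time is $\tOh(n+K^{3.5})$.

\section{Preliminaries}

\subsection{Forests and Mappings}

Forests are rooted, ordered, and labeled, and we identify them with their node sets. We write $\Sub(u)$ for the subtree of $u$ and $|u|$ for its size. In the parenthesis representation of a forest, $u$ has an opening parenthesis at position $o(u)$ and a closing one at position $c(u)$. These two positions are \emph{mates}, and $[o(u)\dd c(u)]$ is the \emph{span} of $u$.

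The \emph{threads} of a pair $(u,v)\in F\times G$ are $(o(u),o(v))$ and $(c(u),c(v))$. A set $M\subseteq F\times G$ is a \emph{mapping} if its threads can be ordered so that both coordinates strictly increase. Equivalently, $M$ is one-to-one and preserves ancestry and the left-to-right order. A pair has \emph{score} $2$ if its labels agree and $1$ otherwise. The \emph{cost} of $M$ is $|F|+|G|-\score(M)$, and $\ted(F,G)$ is the minimum cost~\cite{Tai,Mao}.

Let $\delta(u,v)=\ted(\Sub(u),\Sub(v))$; this value is at least $\big||u|-|v|\big|$. If an optimal mapping contains $(u,v)$, then its restriction to the two subtrees has cost $\delta(u,v)$.

\begin{observation}\label{obs:drop}
Given an order-preserving matching between two lists, removing the first $i$ elements of one list and the first $j$ elements of the other destroys at most $\max(i,j)$ pairs. The same holds for the last elements.
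\end{observation}

We use two known algorithms. Call $\gamma\ge2$ \emph{admissible} if, for two forests of size at most $m$, all values $\delta(u,v)$ can be computed deterministically in $\tOh(m^\gamma)$ time.

\begin{theorem}[\cite{Klein,NPS,JPSX}]\label{thm:all}
The exponent $3$ is admissible, and so is $(3+\omega)/2+\epsilon$ for every $\epsilon>0$.
\end{theorem}

The first part is Klein's algorithm. The second is the algorithm of~\cite{NPS}, where this task is called All-Subtrees-TED, run with the deterministic monotone min-plus product of~\cite{JPSX}.

\begin{theorem}[\cite{AJ}; see also~\cite{KS}]\label{thm:aj}
An optimal mapping between forests of size at most $m$ at distance $d\ge1$ can be found deterministically in $\Oh(md^2\log m)$ time.
\end{theorem}

\subsection{Hints}\label{sec:hints}

A \emph{hint} is a mapping $\A$ in which every pair has equal labels. We identify the two nodes of each pair and call the result a \emph{common} node. All other nodes are \emph{extra}. Let $K\ge2^{17}$ be a power of two that is at least twice the number of extra nodes. We also fix an optimal mapping $\B$, which appears only in the analysis.

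Merge the two parenthesis representations into one sequence in which each parenthesis of a common node appears once. Positions always refer to this sequence, and $N$ denotes its length. At most $K$ positions are extra. For $p\in[0\dd N]$, the \emph{cut} $p$ separates the positions smaller than $p$ from the rest. The cuts of an interval $[a\dd b)$ are $a,\ldots,b$. Since $\B$ leaves at most $K$ parentheses unmatched,
\begin{equation}\label{eq:band}
|p-q|\le2K\quad\text{for every thread $(p,q)$ of $\B$.}
\end{equation}

The \emph{weight} $\wt(u)$ is the number of extra positions in the span of $u$. Two overlapping spans are nested unless they belong to an extra node of $F$ and an extra node of $G$.

\begin{observation}\label{obs:nested}
If $u\in F$ and $v\in G$ have nested spans, then $\delta(u,v)\le\big||u|-|v|\big|+\wt(u)$.
\end{observation}
\begin{proof}
Map each common node of the inner subtree to itself. That subtree has at most $\wt(u)/2$ extra nodes.
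\end{proof}

\section{Forest Contraction}\label{sec:contract}

\begin{proposition}\label{prp:contract}
Given forests $F,G$ of total size $n$, one can construct in $\tOh(n)$ time pairs $(F_i,G_i)$ for $i\in[0\dd r]$, where $r=\Oh(\log n)$, $(F_0,G_0)=(F,G)$, and $|F_r|+|G_r|<32$, such that:
\begin{enumerate}[label=(\alph*)]
\item a mapping of cost $e$ for $(F_{i+1},G_{i+1})$ yields, in linear time, a hint for $(F_i,G_i)$ with at most $4e$ extra nodes;
\item if $\ted(F,G)\le k$ for some $k\ge1$, then $\ted(F_i,G_i)=\Oh(k\log^3n)$ for all $i$.
\end{enumerate}
\end{proposition}
\begin{proof}
View each forest as a binary tree, with a \emph{down link} from a node to its first child and a \emph{right link} to its next sibling. The \emph{type} of a node consists of its label and the directions of its outgoing links. A \emph{tip} has no outgoing link, a \emph{unary} node has one, and a \emph{run} is a path of unary nodes of the same type.

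A link $x\to y$ can be \emph{merged} if $y$ is a tip or both nodes are unary. A merge deletes $x$ from the forest if the link is a right link between unary nodes, and it deletes $y$ otherwise. The survivor receives a new label that encodes the two types and the direction. In the binary tree, this contracts the link. A round applies one of the following rules to both forests; each rule merges disjoint links.
\begin{enumerate}[label=(R\arabic*)]
\item Fix a direction and merge all links of this direction that lead to tips.
\item In each maximal run, merge the first node with the second, the third with the fourth, and so on.
\item Color the types red and blue, and merge all links from a red unary node to a blue unary node.
\end{enumerate}

Suppose that there are $m\ge32$ nodes, including $\ell$ tips. If $\ell\ge m/8$, then (R1) can merge $(\ell-2)/2\ge m/32$ links. Otherwise, at least $m-4\ell\ge m/2$ links join unary nodes. If half of them join equal types, then (R2) merges at least $m/8$ links. If not, a random coloring merges $m/16$ links in expectation, and the method of conditional expectations finds one that is as good. We choose the best rule, so $\Oh(\log n)$ rounds suffice.

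Each deleted node is either a leaf adjacent to a parenthesis of the survivor or the survivor's only child. A round is thus undone by replacing parentheses with strings determined by their labels. For (a), we drop the pairs with different labels, which leaves at most $2e$ nodes unmatched, and expand the remaining pairs.

For (b), we maintain a mapping whose domain is partitioned into \emph{pieces}. A piece is a connected part of the binary tree with at most one link leaving it, called its \emph{hole}, and it is mapped so that types and internal links are preserved.

Initially, take the equal-label pairs of an optimal mapping. Call a node of $F$ bad if it is unmatched or its outgoing links do not correspond to those of its image. A matched node is bad only if an unmatched parenthesis directly follows one of its parentheses or those of its image. Hence, there are $\Oh(k)$ bad nodes. Dropping them and their lowest common ancestors in the binary tree leaves $\Oh(k)$ pieces and $\Oh(k)$ unmatched nodes. In each round, we treat each piece as follows.
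\begin{description}
\item[(R1)] Drop the node at which the hole starts, if any. This leaves at most one piece with a hole and one without. Also drop any piece that is a single tip. The rest is contracted identically in both forests.
\item[(R2)] Split off the longest run of the piece starting at its root and the longest run ending at its hole. The rest is contracted identically. In each forest, a split-off run of $m'$ nodes yields a run of at least $\lfloor(m'-1)/2\rfloor$ merged nodes, and we match that many in order. We still have a mapping: a run consists of consecutive sibling leaves or forms a chain of only children, so all its nodes are related in the same way to each node outside it.
\item[(R3)] Only the root and the start of the hole can be merged with outside nodes. Drop each of them if it is unary and not merged within the piece. The rest is one piece, contracted identically.
\end{description}

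Count the split-off runs separately; each of them remains at most one run. Among the other pieces, the number with a hole stays $\Oh(k)$, and the number without a hole grows by $\Oh(k)$ per round. Each of these pieces creates at most two runs per round. After $i\ge1$ rounds there are therefore $\Oh(ki^2)$ pieces. Every piece contributes $\Oh(1)$ unmatched nodes per round, for a total of $\Oh(ki^3)$.
\end{proof}

\section{Locating Deviations}\label{sec:dev}

From now on, we work in the setting of Section~\ref{sec:hints}. In this section, all threads are threads of $\B$.

\subsection{Heights and Losses}

The \emph{value} of a thread is half the score of its pair. For a position $p$, let $\loss(p)$ be $2$ minus the value of the thread with $F$-end $p$ and minus the value of the thread with $G$-end $p$, where a missing thread has value $0$. The loss of a set is the sum over its positions. The total loss is $2N-2\,\score(\B)\le2N-2\,\score(\A)\le2K$. A positive loss is at least $\frac12$, and extra positions have loss at least $1$.

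A thread with ends $p<q$ has \emph{length} $q-p$ and \emph{crosses} the cuts in $(p\dd q]$. It is \emph{forward} if $p$ is its $F$-end and \emph{backward} otherwise. A thread $(p,p)$ is \emph{trivial}. The \emph{height} $\hgt(a)$ is the number of threads crossing the cut $a$, and $a$ is a \emph{zero cut} if $\hgt(a)=0$.

\begin{lemma}\label{lem:height}
The following statements hold.
\begin{enumerate}[label=(\alph*)]
\item We have $|\hgt(p+1)-\hgt(p)|\le\min(1,\loss(p))$, and the two heights are equal if no thread ends at $p$.
\item If a thread with ends $p<q$ crosses a cut $a$, then $\hgt(a)\le q-p\le\hgt(a)+\loss(p\dd q]$.
\item If an interval has no zero cut, then the threads with an end in it are all forward or all backward.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), if $p$ is both an $F$-end and a $G$-end, then either its thread is trivial or its two threads leave to opposite sides. The height does not change. If $p$ is only one of the two, then the height changes by $1\le\loss(p)$.

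For (b), assume that the thread is forward. By monotonicity, the threads crossing $a$ are exactly those with $F$-end in $(p\dd a)$ and those with $G$-end in $[a\dd q]$. Each position of $(p\dd q]$ that is not such an end has loss at least $1$.

For (c), monotonicity shows that a trivial thread at $p$ makes $p$ and $p+1$ zero cuts. It also shows that a forward and a backward thread cannot cross equal or consecutive cuts.
\end{proof}

The next lemma compares $\B$ with a mapping that follows the hint locally. It is a quantitative form of the greedy matching of identical subtrees and contexts used in~\cite{DGH22,DGH23}.

\begin{lemma}\label{lem:exchange}
Let $I$ be a union of one or two disjoint intervals $[a_j\dd b_j)$. Call a position of $I$ \emph{inner} if it is common and its mate lies in $I$. Let $\nu$ be the number of non-inner positions of $I$ at which some thread ends. For any cuts $a_j\le p_j\le q_j\le b_j$, the inner positions in $\bigcup_j[p_j\dd q_j)$ have total loss at most $3\sum_j(\hgt(p_j)+\hgt(q_j))+7\nu$.
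\end{lemma}
\begin{proof}
Call a thread \emph{affected} if it has an end in $I$ or passes over one of the intervals. Remove from $\B$ all pairs with an affected thread, and map each node with inner positions to itself. The result is a mapping. The added score is the number $m$ of inner positions.

Let $\lambda$ be the loss of all inner positions, and let $H=\sum_j(\hgt(a_j)+\hgt(b_j))$. For an affected thread, its ends in $I$ and its crossings of the cuts $a_j,b_j$ number at least two. Hence, the affected threads have total value at most $\frac12(2m-\lambda+2\nu+H)$.

If only one thread of a pair is affected, then this thread has no inner end. So it either has a non-inner end in $I$ or crosses some $p_j$. Thus, at most $2\nu+\sum_j\hgt(p_j)$ unaffected threads are removed. The optimality of $\B$ now gives $\lambda\le H+6\nu+2\sum_j\hgt(p_j)$.

By Lemma~\ref{lem:height}(a), $H$ is at most $\sum_j(\hgt(p_j)+\hgt(q_j))+\nu$ plus the loss of the inner positions outside $\bigcup_j[p_j\dd q_j)$. Substituting this bound completes the proof.
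\end{proof}

A set of positions is \emph{closed} if it contains the mate of each of its common positions. Its non-inner positions are then extra, and each has loss at most $2$.

\begin{corollary}\label{cor:exchange}
If $I$ is closed and has at most $2d$ extra positions, then
\[\textstyle\sum_j\loss[p_j\dd q_j)\le3\sum_j(\hgt(p_j)+\hgt(q_j))+18d.\]
\end{corollary}

\subsection{Clusters and Segments}

For a power of two $d\le2K$, cut the sequence after every $d$th extra position. This yields $\Oh(K/d)$ \emph{blocks}, and only one block if $d=2K$. Consider the common nodes whose parentheses lie in two different blocks, and group them by this pair of blocks. There are $\Oh(K/d)$ groups, because these pairs form an outerplanar graph.

Each group is a nested family. If $u$ is its outermost node and $u'$ its innermost node, then $[o(u)\dd o(u')]$ and $[c(u')\dd c(u)]$ are the \emph{sides} of a \emph{two-sided $d$-cluster}, and the nodes of the group are its \emph{rungs}. Any other common node with a parenthesis in a side lies between two consecutive rung parentheses of that side. Thus, these clusters are closed and disjoint. Each maximal remaining interval of a block is closed as well, and we call it a \emph{one-sided $d$-cluster}.

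Every $d$-cluster has at most $2d$ extra positions. When $d$ is halved, blocks and groups only split, and the outermost and innermost nodes of a group keep these roles in their new groups. Therefore, each side of a $d$-cluster lies within a side of a $2d$-cluster.

Next, we measure repetitiveness. A node is \emph{pure} if its weight is $0$. A pure node is \emph{fresh} if no pure node with an identical subtree opens at one of the $2K$ positions before it. A \emph{landmark} is the opening position of a fresh node with no fresh proper descendant. The span of every fresh node contains a landmark. We partition $[0\dd N)$ into \emph{segments} of $10K$ landmarks each, except that the last one may have fewer. All these objects can be constructed in $\tOh(n)$ time, after naming the subtrees so that exactly the identical ones share a name.

\begin{lemma}\label{lem:zero}
Every segment has a zero cut.
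\end{lemma}
\begin{proof}
The last segment has the zero cut $N$. Suppose that another segment has none, and assume by symmetry and Lemma~\ref{lem:height}(c) that its threads are forward. Its landmarks belong to nodes with disjoint spans, and all but one of these spans lie in the segment.

Let $v$ be such a node. If its span has loss $0$, then $(u,v)\in\B$ for some $u$ that opens at one of the $2K$ positions before $v$. If the span of $u$ had loss $0$ too, then $u$ would be a pure copy of $v$, although $v$ is fresh. So one of the two spans contains a position with positive loss. The nodes $u$ also have disjoint spans, and at most $4K$ positions have positive loss. Hence, there are at most $8K+1$ landmarks, a contradiction.
\end{proof}

Let $X,Y$ be the sides of a two-sided cluster, in either order. Scan $X$ from the end facing $Y$. Take the first $2K$ positions, and then the $2K$ positions starting at the next rung parenthesis. A rung with a parenthesis in one of these two windows is \emph{exceptional} for $X$.

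\begin{lemma}\label{lem:rung}
Suppose that a non-exceptional rung $u$ has a parenthesis between two zero cuts of $X$. Then every common node that $\B$ pairs with $u$, in either direction, is a rung of the same cluster.
\end{lemma}
\begin{proof}
Such a node $u'$ has a parenthesis between the same zero cuts. If $u'$ is not a rung, then its span lies in $X$ and contains no rung parenthesis. One of its threads leads to $Y$, so by~\eqref{eq:band} its span starts in the first window. It therefore ends before the second window. Applying~\eqref{eq:band} to the other thread shows that $u$ is exceptional.
\end{proof}

\subsection{Marking Segments}

\begin{proposition}\label{prp:mark}
Given $\A$ and a power of two $s\in[2^{13}\dd K]$, one can find in $\tOh(n)$ time $\tOh(K/s)$ segments that contain every position $p$ with $\hgt(p)\ge s$.
\end{proposition}
\begin{proof}
Let $d_0=2^{-13}s$, and let $C$ be a sufficiently large constant. We mark segments as follows.
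\begin{enumerate}
\item Mark each segment containing the first or last position of a side of a $d_0$-cluster.
\item For each power of two $d\in[d_0\dd2K]$ and each two-sided $d$-cluster, with its sides $X,Y$ in either order:
\begin{enumerate}
\item Mark the segments containing the $X$-parentheses of exceptional rungs.
\item For each power of two $w\le2K$, call a rung \emph{tall} if some rung is at distance at most $w$ from it in $Y$ and at least $s/16$ from it in $X$. Call a segment \emph{loaded} if it contains the $X$-parentheses of at least $s/32$ tall rungs. Mark the first $Cd/s$ and the last $Cd/s$ loaded segments.
\end{enumerate}
\end{enumerate}
We return all segments within three segments of a marked one. There are $\Oh((K/s)\log^2K)$ of them, and each choice of $d$ and $w$ takes linear time.

Suppose that $\hgt(p)\ge s$. Let $J$ be the interval between the nearest zero cuts around $p$. By Lemma~\ref{lem:zero}, it lies within the segment of $p$ and its two neighbors. We may assume that Steps 1 and 2(a) mark nothing within three segments of $p$. Then, for every $d\ge d_0$, the interval $J$ lies strictly inside a side $X_d$ of a $d$-cluster $T_d$. The \emph{zone} of $X_d$ is the interval between its first and last zero cuts.

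\begin{claim}\label{clm:scale}
The cluster $T_{d_0}$ is two-sided. Moreover, for some $d\ge d_0$, all its rungs are rungs of $T_d$, all cuts of the other side $Y_d$ have height greater than $d$, and the zone of $X_d$ has loss at most $48d$.
\end{claim}
\begin{proof}
Let $m_d$ be the least height of a cut of $Y_d$, or $0$ if $T_d$ is one-sided. By Corollary~\ref{cor:exchange}, the zone of $X_d$ has loss at most $6m_d+18d$. Since $\loss(J)\ge2s$, we get $m_{d_0}>d_0$.

Take the largest $d$ such that $m_d>d$ and $T_d$ has all rungs of $T_{d_0}$ among its rungs. Then $d<2K$. If the rungs of $T_d$ join different blocks at scale $2d$, they are rungs of $T_{2d}$. In this case, $m_{2d}\le2d$, so even the zone of $X_{2d}\supseteq X_d$ has loss at most $48d$. Otherwise, the span of the outermost rung of $T_d$ lies in one block at scale $2d$. This span is closed and contains $X_d$, so Corollary~\ref{cor:exchange} gives the bound $18d$.
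\end{proof}

Fix this $d$, and write $X=X_d$ and $Y=Y_d$.

\begin{claim}\label{clm:loaded}
For some $w$, a loaded segment meets $J$. Moreover, $\B$ pairs two rungs whose $X$-parentheses lie in $J$ and whose $Y$-parentheses $y_1,y_2$ satisfy $y_2-y_1>w/2$.
\end{claim}
\begin{proof}
Let $p_1<p<q_1$ be the nearest cuts of height $s/16$. Extend $[p_1\dd q_1)$ in both directions as far as possible without adding a rung parenthesis of $T_{d_0}$. We apply Lemma~\ref{lem:exchange} to the resulting interval. Its non-inner positions are the rung parentheses in $[p_1\dd q_1)$ and at most $2d_0$ extra positions. The height rises and falls by at least $15s/16$, so Lemma~\ref{lem:height}(a) gives $30s/16\le(6s/16+7\nu)+\nu$. Thus, $\nu\ge3s/16$.

Choose a thread at each position counted by $\nu$. Its other end lies in $J$. Discarding the positions that are extra or whose thread leads to an extra position leaves at least $3s/16-4d_0\ge s/8$ rung parentheses. By Lemma~\ref{lem:rung}, their threads lead to rungs of $T_d$, and by Lemma~\ref{lem:height}(b,c) these threads have length at least $s/16$. Let $y_1<y_2$ be the ends of the longest corresponding thread in $Y$, and choose $w$ with $w/2<y_2-y_1\le w$. All the remaining rungs are tall, and one of the three segments contains at least $s/24$ of them.
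\end{proof}

\begin{claim}\label{clm:high}
Either all cuts $a\le y_1$ of $Y$ or all cuts $a>y_2$ of $Y$ have height at least $w/50$.
\end{claim}
\begin{proof}
Otherwise, take cuts $p_2\le y_1$ and $q_2>y_2$ of smaller height. Claim~\ref{clm:scale} gives $d<w/50$. Corollary~\ref{cor:exchange}, used with a single zero cut in $X$, yields $\loss[p_2\dd q_2)<24w/50$. By Lemma~\ref{lem:height}(b,a),
\[y_2-y_1\le\hgt(y_1+1)+\loss(y_1\dd y_2]\le\hgt(p_2)+\loss[p_2\dd q_2)<w/2,\]
a contradiction.
\end{proof}

The rungs are nested. Hence, for one of the two components $X'$ of $X\sm J$, all rungs with a parenthesis in $X'$ have their other parenthesis in the high part of $Y$ given by Claim~\ref{clm:high}. We show that only $\Oh(d/s)$ loaded segments meet $X'$. Step 2(b) then marks the segment of Claim~\ref{clm:loaded}, as required.

Apart from $\Oh(1)$ exceptions, a segment meeting $X'$ lies in $X'$ together with both its neighbors, and none of the three contains a parenthesis of an exceptional rung. For such a segment, choose a zero cut in each neighbor, and let $Q$ be the interval between them. These intervals lie in the zone of $X$ and cover each position at most three times. By Claim~\ref{clm:scale}, only $\Oh(d/s)$ of them have loss at least $d_0$. It remains to show that the segment is not loaded if $\loss(Q)<d_0$.

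In that case, every thread with an end in $Q$ stays in $Q$ and has length at most $2d_0$, by Lemma~\ref{lem:height}(a,b). If it joins two rungs, then the corresponding thread in $Y$ has length at least $w/50$, and all these threads in $Y$ have the same direction.

Regard $\B$ as a partial injection on nodes. Let $u$ be a tall rung with a parenthesis in $Q$, and let $u'$ be a rung that makes it tall. Starting from $u$, apply $\B$ or $\B^{-1}$ fifty times, choosing the one whose direction in $Y$ points towards $u'$. Suppose that all parentheses visited in $Q$ have loss $0$. Then all steps are defined and, by Lemma~\ref{lem:rung}, visit only rungs. We move by at least $w$ in $Y$, so we reach or pass $u'$. We therefore move by at least $s/16>100d_0$ in $X$, which is impossible.

Thus, every tall rung in $Q$ is within fifty steps of one of at most $2d_0$ nodes with a parenthesis of positive loss in $Q$. There are at most $202d_0<s/32$ such rungs, so the segment is not loaded.
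\end{proof}

\section{Furthest-Reaching Sweeps}\label{sec:sweep}

An \emph{estimate} is a function $D:F\times G\to\mathbb{Z}_{\ge0}\cup\{\infty\}$ with $D\ge\delta$ that can be evaluated in $\tOh(1)$ time. We always set $D(u,v)=0$ for identical subtrees. An estimate is \emph{tight at $u$} if $D(u,v)=\delta(u,v)$ whenever $(u,v)\in\B$. This section extends a tight estimate to the nodes of a path. The order of processing follows Klein~\cite{Klein}, the transitions follow Zhang and Shasha~\cite{ZS}, and the pruning follows~\cite{Myers,LV}.

\subsection{Regions and States}

Given a cut, called the \emph{pivot}, a node of a forest is \emph{left} if it closes before the pivot, \emph{right} if it opens after the pivot, and \emph{central} otherwise. Let $L$ list the left and central nodes in the order in which a leftward scan from the pivot first meets them. Let $R$ similarly list the right and central nodes for a rightward scan. Removing the central nodes gives lists $L^\circ$ and $R^\circ$.

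A \emph{region} is the union of a prefix of $L$ and a prefix of $R$. It is of the \emph{first kind} if it is also a union of prefixes of $L^\circ$ and $R$, and of the \emph{second kind} if it is also a union of prefixes of $L$ and $R^\circ$. The central nodes appear in the same order in $L$ and $R$, so every region is of at least one kind. The two lists of a kind partition the forest, and the two prefix lengths are the \emph{coordinates} of the region in this kind.

Fix $z\in F$, and let $P=\Sub(z)\sm\{z\}$. The pivot of $F$ is $x=o(z)+1$, and the pivot of $G$ is some cut $y$. A mapping \emph{respects} $(x,y)$ if each of its threads $(p,q)$ has $p<x$ exactly when $q<y$. Such a mapping matches each of the four lists of $F$ with the corresponding list of $G$, preserving order.

We order $F$ by going through its central nodes bottom-up. For each, we take the remaining left nodes below it in the order of $L$, then the remaining right nodes below it in the order of $R$, and then the node itself. Every \emph{initial set} of this order is a region of both kinds. The set $P$ and the subtrees of central nodes are initial sets.

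A \emph{state} $(U,W,e)$ consists of an initial set $U$, a region $W$ of $G$, and a cost $e$. Let $u$ be the next node after $U$, and let $v_L,v_R$ be the first nodes outside $W$ in the lists $L,R$ of $G$. Whenever these nodes exist, we have the following transitions.
\begin{itemize}
\item Add $u$ to $U$ at cost $1$.
\item If $u$ is not right, add $v_L$ to $W$ at cost $1$. If $u$ is not left, add $v_R$ to $W$ at cost $1$.
\item If $u$ and $v_L$ are both left, \emph{jump}: add their subtrees at cost $D(u,v_L)$. Do the same with $v_R$ if $u$ and $v_R$ are both right.
\item If $u$ is central and $v_L=v_R$, add both nodes, at cost $0$ for equal labels and $1$ otherwise.
\end{itemize}

A new state is assigned the first kind if $W$ is of that kind, and the second kind otherwise. Its \emph{offset} $(a,b)$ is the vector of coordinates of $W$ minus that of $U$, so $a+b=|W|-|U|$. Its \emph{diagonal} consists of its kind and its offset. To \emph{slide} a state is to apply zero-cost transitions for as long as possible. They keep $W$ of the assigned kind and preserve the offset, so the state keeps its diagonal.

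A \emph{sweep} receives seed states, an integer $t\in[1\dd K]$, and an initial set $U_{\mathrm{end}}$ at which all transitions stop. Initially, the seeds are pending. For $e=0,\ldots,K$, it processes the pending states of cost $e$ as follows.
\begin{enumerate}
\item Discard the states with $e>|a+b|+t$.
\item On each diagonal, keep one state with the largest $U$, slide it, and \emph{record} the result.
\item Make the successors of the recorded states pending. Their costs exceed $e$.
\end{enumerate}

\begin{lemma}\label{lem:slide}
After $\tOh(n)$-time preprocessing shared by all sweeps, each transition and each slide takes $\tOh(1)$ time.
\end{lemma}
\begin{proof}
We store a region as its numbers of left, central, and right nodes. The list $R^\circ$ is a suffix of the preorder, $L^\circ$ is a suffix of the reversed postorder, and the central nodes are reached by level-ancestor queries. This handles transitions.

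Write both traversals as strings of pairs (label, subtree size). To perform a maximal batch of zero-cost jumps on one side, find the longest common prefix of the two remaining lists by a longest common extension query, stopping at the next central node outside $U$ or $W$. The batch ends at the first node whose subtree does not fit in this prefix, which we find with range-maximum queries.

After one batch on each side, the slide either ends or adds two central nodes. In the latter case, $U$ and $W$ are whole subtrees. We climb from both roots while the parents' labels, the forests of left siblings, and the forests of right siblings agree. This takes $\Oh(\log n)$ time once we have named these triples and their sequences along all upward paths whose length is a power of two. One more batch on each side completes the slide.
\end{proof}

\subsection{Correctness of a Sweep}

A \emph{target} $(U^*,W^*)$ consists of an initial set $U^*\supseteq P$ and a region $W^*$ of both kinds, each closed under taking descendants. It has an offset $(a^*,b^*)$ in either kind. Define
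\[E(U^*,W^*)=\min\big(e+|a-a^*|+|b-b^*|\big),\]
where the minimum ranges over the recorded states with $U\supseteq U^*$, and both offsets are taken in the kind of the state.

Call a state \emph{valid} if some mapping $M\subseteq U\times W$ has the following properties.
\begin{itemize}
\item We have $|U|+|W|-\score(M)\le e$.
\item The subtrees of all nodes used by $M$ lie in $U$ and $W$, respectively.
\item $M$ respects $(x',y)$, where either $x'=x$, or $P\subseteq U$ and $x\le x'\le c(z)$.
\end{itemize}
The freedom in $x'$ will let us change the pivot of $G$. It does not affect the classification or the order of nodes outside $P$. A valid state has $e\ge|a+b|$.

\begin{lemma}\label{lem:sound}
If the seeds are valid, then so are all states of the sweep, and $E(U^*,W^*)\ge\ted(U^*,W^*)$ holds for every target.
\end{lemma}
\begin{proof}
A left node outside a region lies to the left of every subtree contained in the region, and symmetrically for right nodes. Hence, a jump can extend $M$ by an optimal mapping of the two subtrees. When two central nodes are added, $U$ and $W$ are exactly their proper descendants, so this pair extends $M$ too. Validity is thus preserved.

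Consider a valid state with $U\supseteq U^*$ and one of the two lists of its kind. Let the coordinate of $U$ exceed that of $U^*$ by $i\ge0$, and let the coordinate of $W$ exceed that of $W^*$ by $j$, which may be negative. By Observation~\ref{obs:drop}, restricting $M$ to the target destroys at most $\max(i,j)$ pairs in this list. The cost changes by at most $2\max(i,j)-i-j=|i-j|$. Over the two lists, this sums to $|a-a^*|+|b-b^*|$.
\end{proof}

Fix a target and an integer $\Delta\le\min(K,\big||W^*|-|U^*|\big|+t)$. A state with $U\subseteq U^*$ is \emph{promising} if some $M\subseteq\B\cap((U^*\sm U)\times(W^*\sm W))$ respects $(x,y)$ and satisfies
\begin{equation}\label{eq:promising}
e+|U^*\sm U|+|W^*\triangle W|-\score(M)\le\Delta.
\end{equation}

\begin{lemma}\label{lem:complete}
Suppose that $D$ is tight at all left and right nodes of $U_{\mathrm{end}}$ and that some seed is promising. If $U^*\subseteq U_{\mathrm{end}}$, then $E(U^*,W^*)\le\Delta$. Otherwise, the sweep records a promising state with $U=U_{\mathrm{end}}$.
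\end{lemma}
\begin{proof}
Consider a pending promising state. In one list of its kind, let $f\ge0$ and $g$ be the coordinates of $U^*$ and $W^*$ minus those of $U$ and $W$, respectively. Write $g^+=\max(g,0)$. The list contains at most $\min(f,g^+)$ pairs of $M$, so it contributes at least $f+|g|-2\min(f,g^+)=|f-g|$ to~\eqref{eq:promising}. Therefore,
\begin{equation}\label{eq:offset}
e+|a-a^*|+|b-b^*|\le\Delta.
\end{equation}
This implies $e\le K$ and $e\le|a+b|+t$. Hence, the sweep records a state $(U',W',e)$ on the same diagonal with $U'\supseteq U$. If $U'\supseteq U^*$, then~\eqref{eq:offset} gives $E(U^*,W^*)\le\Delta$.

Otherwise, we claim that the recorded state is promising. In each list, the two coordinates have grown by the same amount $i$. The term $f+|g|$ drops by $2\min(i,g^+)$. By Observation~\ref{obs:drop}, restricting $M$ to the nodes outside $U'$ and $W'$ removes at most $\min(i,g^+)$ pairs from this list. So~\eqref{eq:promising} still holds.

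If $U'=U_{\mathrm{end}}$, we are done. If not, let $u$ be the next node; we show that some successor is promising.
\begin{itemize}
\item If $M$ does not use $u$, add $u$ at cost $1$.
\item Suppose that $(u,v)\in M$, the node $u$ is not right, and $v\ne v_L$. Then $v_L$ precedes $v$ in $L$, so $v_L\in W^*$. Since $u$ is the first remaining node of its list $L$, the mapping $M$ does not use $v_L$. Add $v_L$ at cost $1$. The case of $v_R$ is symmetric.
\item Otherwise, $(u,v)\in M$ and the jump or the central transition for $(u,v)$ is available. Remove from $M$ the pairs on the added nodes. For a jump, their score is at most $|u|+|v|-\delta(u,v)$, and $D(u,v)=\delta(u,v)$ by tightness. For a central transition, the cost and the score sum to $2$.
\end{itemize}
Each case preserves~\eqref{eq:promising}. The successor is pending and has a larger cost, so the argument terminates.
\end{proof}

\subsection{Paths and Single Pairs}

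\begin{proposition}\label{prp:sweep}
After the preprocessing of Lemma~\ref{lem:slide}, the following tasks can be performed.
\begin{enumerate}[label=(\alph*)]
\item Suppose that $D$ is tight at all proper descendants of $u$. Given $v$, compute in $\tOh(K^2)$ time an upper bound on $\delta(u,v)$ that is exact if $(u,v)\in\B$.
\item Let $\pi$ be a path of $F$ from $r$ down to $z$, where $|z|>5K$, and suppose that $D$ is tight on $\Sub(r)\sm\pi$. Given $t\in[1\dd K]$, construct in $\tOh(K^2t)$ time an estimate that is exact for all $(u,v)\in\B$ with $u\in\pi$ and $\delta(u,v)\le\big||u|-|v|\big|+t$.
\end{enumerate}
\end{proposition}
\begin{proof}
A \emph{one-sided} sweep has the single seed $(\emptyset,\emptyset,0)$ and $U_{\mathrm{end}}=P$. All nodes of $P$ are right, so every $W$ is a prefix of $R$, and every state has the first kind and $a=0$. Such a sweep records $\Oh(Kt)$ states.

For (a), run a one-sided sweep with $z=u$, $y=o(v)+1$, and $t=K$. Return $E(P,\Sub(v)\sm\{v\})$, plus $1$ if the labels of $u$ and $v$ differ. By Lemma~\ref{lem:sound}, this is an upper bound. If $(u,v)\in\B$, then the seed is promising for $\Delta$ equal to the cost of $\B$ on the target, and Lemma~\ref{lem:complete} applies.

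For (b), run a one-sided sweep for every pivot $y$ with $|y-x|\le2K$. Let $y_0=x+2K$, and consider a recorded state $(P,W,e)$. The set $W$ consists of the nodes with a parenthesis in some interval $[y\dd y')$. Since $|W|\ge|P|-K\ge4K$, we have $y\le y_0\le y'$. Hence, $W$ is also a region for the pivot $y_0$. The state stays valid: its mapping uses only nodes of $P$ in $F$, so it respects $(x',y_0)$ for some $x'\in[x\dd c(z)]$. Use all these states as the seeds of one more sweep, with pivot $y_0$ and $U_{\mathrm{end}}=\Sub(r)$.

In a seed, a left or central node of $W$ either has a parenthesis in $[y\dd y_0)$ or was central for $y$ and added at cost $1$. Thus, the seeds have offsets $\Oh(K)$. A transition changes the differences between the numbers of left, central, and right nodes in $W$ and $U$ by at most its cost. The last sweep therefore has $\Oh(K^2)$ diagonals and records at most $t+1$ states on each.

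Now take $(u,v)\in\B$ as in the statement, the target $(\Sub(u),\Sub(v))$, and $\Delta=\delta(u,v)\le K$. By~\eqref{eq:band}, $\B$ respects $(x,y)$ for one of the pivots $y$ that we tried. The node $v$ is central for this pivot, and Lemma~\ref{lem:complete} provides a promising recorded state with $U=P$. Every parenthesis of $F\sm P$ lies before $x$ or at a position at least $c(z)\ge x+10K$. By~\eqref{eq:band}, the pairs of $\B$ on $F\sm P$ therefore respect $(x,y_0)$. So $v$ is central for $y_0$, and the state is a promising seed of the last sweep. Lemmas~\ref{lem:sound} and~\ref{lem:complete} give $E(\Sub(u),\Sub(v))=\Delta$.

It remains to evaluate $E$ quickly. For each kind, offset $(a',b')$ of magnitude $\Oh(K)$, and integer $e'$ with $0\le e'-|a'+b'|\le t$, tabulate the largest $|U|$ of a recorded state of this kind with $e+|a-a'|+|b-b'|\le e'$. Each entry follows from the state recorded there and from five entries for $e'-1$, at the same and the adjacent offsets. The quantity $e'-|a'+b'|$ never decreases along these dependencies, so entries outside the table are not needed. A query uses binary search over $e'$ in both kinds. It returns $\infty$ if this fails or $v$ is not central.
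\end{proof}

\section{Main Algorithm}

Fix an admissible exponent $\gamma$. A node $u\in F$ is \emph{small} if $|u|\le5K$ and \emph{large} otherwise. Our estimate $D$ is the minimum of several upper bounds on $\delta$. Besides $0$ for identical subtrees, it includes the bound of Observation~\ref{obs:nested}, which is exact whenever $u$ is pure and the two spans overlap.

\subsection{Small Subtrees}

\begin{proposition}\label{prp:small}
An estimate tight at all small nodes can be constructed in $\tOh(n+K^{\gamma+1})$ time.
\end{proposition}
\begin{proof}
If $(u,v)\in\B$ and $u$ is small, then both spans have length at most $16K$ by~\eqref{eq:band}. Pairs whose spans have length at most $2^{17}$ are evaluated on demand. For each power of two $s\in(2^{17}\dd16K]$, we handle the pairs whose longer span has length in $(s/2\dd s]$.

Apply Proposition~\ref{prp:mark} to $s/16$. The \emph{centers} are all extra positions and, for each returned segment $[a\dd b)$, the landmarks in $[a-20K\dd b+40K)$ and the multiples of $s$ in $[a-40K\dd a)$. There are $\tOh(K^2/s)$ centers.

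Let $F_q$ and $G_q$ be the forests induced by the nodes with spans in $[q-2s\dd q+2s]$. For each center $q$ and each multiple $q'$ of $s$ with $|q-q'|\le2K+2s$, compute all subtree distances for $(F_q,G_{q'})$ and for $(F_{q'},G_q)$. Store them in a dictionary indexed by the names of the two subtrees. These calls take $\tOh((K^3/s^2)\cdot s^\gamma)\le\tOh(K^{\gamma+1})$ time. They cover every pair of nodes with spans of length at most $s$ that open within $2K$ of each other, provided that one of them opens within $s$ of a center.

Consider $(u,v)\in\B$ at this scale, with non-identical subtrees. If either span contains an extra position, the pair is covered. If both nodes are pure and their spans overlap, Observation~\ref{obs:nested} is exact. So assume that they are pure and have disjoint spans.

Let $I$ be the longer span, and let $h$ be the larger height of its two boundary cuts. Lemma~\ref{lem:exchange} gives $\loss(I)\le6h$. Every position of $I$ either has loss at least $1$ or has a thread leading to the other span, and there are at most $h$ such threads. Thus, $s/2<|I|\le7h$, and a boundary cut of $I$ lies in a returned segment $[a\dd b)$. In particular, both nodes open in $[a-20K\dd b+20K)$.

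As long as the node that opens later is not fresh and opens at position $a-20K$ or beyond, replace it by a pure copy opening at one of the $2K$ positions before it. The two subtrees keep their names, and their openings stay within $2K$ of each other. When the process stops, either the later node is fresh, and its span contains a landmark that is a center, or it opens in $[a-22K\dd a-20K)$, within $s$ of a center. In both cases, the dictionary contains $\delta(u,v)$.
\end{proof}

\subsection{Large Subtrees}

\begin{theorem}\label{thm:refine}
Given forests $F,G$ of total size $n$ and a hint with at most $K/2$ extra nodes, an optimal mapping can be found in $\tOh(n+K^{3.5}+K^{\gamma+1})$ time.
\end{theorem}
\begin{proof}
Add a common root above both forests. By Observation~\ref{obs:drop}, applied to the preorders, removing these roots from a mapping never increases its cost. So the distance is unchanged, and we may choose $\B$ to contain the pair of roots.

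We start from Proposition~\ref{prp:small} and make $D$ tight at the large nodes. If $u$ is large and $(u,v)\in\B$, then the two spans overlap by~\eqref{eq:band}. Hence, $D$ is already tight at pure large nodes.

Decompose the large nodes of positive weight into paths by connecting each of them to its heaviest child of this sort, if it has one. Let $\wt(\pi)$ be the weight of the top node of a path $\pi$. Unless that node is the root, its parent is at least twice as heavy. Each extra position is therefore counted $\Oh(\log K)$ times, and
\[\textstyle\sum_\pi\wt(\pi)=\Oh(K\log K).\]
We process the paths bottom-up.
\begin{itemize}
\item If $\wt(\pi)>\sqrt K$, apply Proposition~\ref{prp:sweep}(b) with $t=K$. There are $\tOh(\sqrt K)$ such paths, and each costs $\tOh(K^3)$ time.
\item Otherwise, apply Proposition~\ref{prp:sweep}(b) with $t=\wt(\pi)$. This takes $\tOh(K^3)$ time in total, and by Observation~\ref{obs:nested} it handles all pairs of $\B$ with nested spans. In any other pair $(u,v)\in\B$ with $u\in\pi$, both nodes are extra and $v$ has a parenthesis in the span of $u$. There are at most $\wt(\pi)^2$ such candidates. We apply Proposition~\ref{prp:sweep}(a) to each of them, going up the path. Over all paths, these are $\tOh(K^{1.5})$ calls of cost $\tOh(K^2)$.
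\end{itemize}
Now $D$ is tight everywhere, and its value at the roots is $\ted(F,G)$.

To recover a mapping, we store predecessors of states and remember which state attains each table entry. For a value obtained from a sweep, we follow the proof of Lemma~\ref{lem:sound}: we trace back $\Oh(K)$ transitions and slides, and recurse into the positive-cost jumps inside the target. The values of these jumps sum to at most the current value, so the recursion has at most $K$ leaves. Its depth is $\Oh(K)$, since each call concerns an extra node or passes to another path. Tracing thus takes $\tOh(K^3)$ time. The pairs given by slides and by Observation~\ref{obs:nested} are listed in $\tOh(n)$ total time. Finally, we expand dictionary values with Theorem~\ref{thm:aj}. They concern subtrees of size $\Oh(K)$ and sum to at most $K$, so this also takes $\tOh(K^3)$ time.
\end{proof}

\subsection{From Coarse to Fine}

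\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $k\le n$. Construct the sequence of Proposition~\ref{prp:contract} and solve its last instance directly. For $i=r-1,\ldots,0$, turn the optimal mapping for $(F_{i+1},G_{i+1})$ into a hint for $(F_i,G_i)$ and apply Theorem~\ref{thm:refine}. If a computed distance exceeds the $\Oh(k\log^3n)$ bound of Proposition~\ref{prp:contract}(b), then $\ted(F,G)>k$, and we return $\infty$. Otherwise, we obtain $\ted(F,G)$ and compare it with $k$.

There are $\Oh(\log n)$ calls, each with $K=\Oh(k\log^3n)$, so the total time is $\tOh(n+k^{3.5}+k^{\gamma+1})$. The two exponents of Theorem~\ref{thm:all} give the two claimed bounds.
\end{proof}

\section{Conclusion}

We have shown that an $\tOh(m^\gamma)$-time algorithm for all subtree distances yields an $\tOh(n+k^{3.5}+k^{\gamma+1})$-time algorithm for bounded tree edit distance. We leave open whether $\tOh(n+k^\gamma)$, or even $\tOh(n+k^3)$, is possible. Two steps stand in the way. One is the $\tOh(k)$ independent calls on forests of size $\Oh(k)$ in Proposition~\ref{prp:small}. The other is the treatment of extra nodes whose spans overlap without nesting, which alone causes the $k^{3.5}$ term. Our exchange and pruning arguments use unit costs, so they do not improve the bound of~\cite{KS} for the weighted problem.

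\end{document}
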